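% Claude. Autonomous unpublished manuscript
\overfullrule=0pt
\input amssym
\def\ds{{\frak{ds}}}
\def\krv{{\frak{krv}}}
\def\qed{\hfill{$\square$}}
\centerline{\bf The mixed pentagon equation implies the octagon equation at every level}
\vskip .6cm
\noindent {\bf Abstract.} We show that for every $N\ge 1$, the solutions of Enriquez's mixed pentagon equation of level $N$ satisfy the octagon equation, so that cyclotomic associators are defined by a single equation\footnote{${}^1$}{The case $N=1$ is Furusho's theorem that the pentagon implies the hexagons [7], and the case $N=2$ is due to Enriquez and Furusho [5]. To our knowledge no case $N\ge 3$ was known.}. The octagon is in fact a consequence of the double shuffle relations at $N$-th roots of unity. We also obtain an injection of Racinet's cyclotomic double shuffle Lie algebra into the Kashiwara-Vergne Lie algebra on $N+1$ generators.
\vskip .5cm
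\noindent {\bf \S 1. Background and main result}
\vskip .3cm
\noindent Fix a field $k$ of characteristic $0$ and a cyclic group $\Gamma$ of order $N$, written multiplicatively. Let $A$ be the algebra of non-commutative power series in primitive variables $x$ and $y_\sigma$ ($\sigma\in\Gamma$). We write $(h|w)$ for the coefficient of a word $w$ in $h$, and set
$$y=y_1,\qquad \bar y=\sum_\sigma y_\sigma,\qquad z=-x-\bar y.$$
The group $\Gamma$ acts on $A$ by $\tau(x)=x$, $\tau(y_\sigma)=y_{\tau\sigma}$. The {\it inversion} is the involutive automorphism $\theta$ with $\theta(x)=z$, $\theta(y_\sigma)=y_{\sigma^{-1}}$. We call $h\in A$ {\it normalized} if it is group-like and $(h|x)=(h|y)=0$.
\vskip .3cm
\noindent {\bf Definition of the double shuffle relations} ([10]). Let $W$ be the completed free algebra on letters $Y_{n,\sigma}$ of degree $n$ ($n\ge 1$, $\sigma\in\Gamma$), with the coproduct
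$$\Delta_*(Y_{n,\sigma})=Y_{n,\sigma}\otimes 1+1\otimes Y_{n,\sigma}+\sum_{i+j=n,\ \alpha\beta=\sigma}Y_{i,\alpha}\otimes Y_{j,\beta}.$$
Let $\pi:A\rightarrow W$ be the linear map which kills the words ending in $x$ and satisfies
$$\pi(x^{n_1-1}y_{\sigma_1}\cdots x^{n_r-1}y_{\sigma_r})=(-1)^rY_{n_1,\sigma_1}Y_{n_2,\sigma_1^{-1}\sigma_2}\cdots Y_{n_r,\sigma_{r-1}^{-1}\sigma_r}.$$
A normalized series $h$ satisfies the {\it double shuffle relations} if
$$h_*=\exp\Bigl(\sum_{n\ge 2}{{(-1)^n}\over{n}}(h|x^{n-1}y)\,Y_{1,1}^n\Bigr)\,\pi(h)$$
is group-like for $\Delta_*$\footnote{${}^2$}{Other conventions replace $Y_{n,\sigma}$ by $Y_{n,\sigma^{-1}}$, which preserves $\Delta_*$, or use $-y_\sigma$ as the generator.}.
\vskip .3cm
\noindent {\bf Definition of cyclotomic associators} ([4], [5]). Consider the Lie algebra with generators $t^{1i}$ and $t^{ij}_\sigma=t^{ji}_{\sigma^{-1}}$ and relations
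$$[t^{ij}_\sigma,t^{il}_{\sigma\tau}+t^{jl}_\tau]=[t^{1i},t^{jl}_\sigma]=[t^{1i},t^{1j}+t^{ij}]=[t^{1i}+t^{1j}+t^{ij},t^{ij}_\sigma]=0,$$
where $\{i,j,l\}=\{2,3,4\}$ and $t^{ij}=\sum_\sigma t^{ij}_\sigma$. For a group-like series $g$ in two variables and a normalized series $h=h(x;y_\sigma)$, the {\it mixed pentagon equation} is
$$\eqalign{&h(t^{12};t^{23}_\sigma+t^{24}_\sigma)\,h(t^{13}+t^{23};t^{34}_\sigma)\cr
&\qquad=g(t^{23}_1,t^{34}_1)\,h(t^{12}+t^{13}+t^{23};t^{24}_\sigma+t^{34}_\sigma)\,h(t^{12};t^{23}_\sigma).}\eqno(1)$$
For a generator $\zeta$ of $\Gamma$ and a scalar $\mu$, the {\it octagon equation} is
$$\zeta(h)^{-1}\,e^{\mu y_\zeta/2}\,\zeta(\theta h)\,e^{\mu z/N}\,(\theta h)^{-1}\,e^{\mu y/2}\,h\,e^{\mu x/N}=1.\eqno(2)$$
The pair $(g,h)$ is a {\it cyclotomic associator} with parameters $(\zeta,\mu)$ if it satisfies (1) and (2) and $g$ is a Drinfeld associator [2] with parameter $\mu$. For $\mu=0$, the definition of Enriquez's cyclotomic Grothendieck-Teichm\"uller group also includes the {\it special action condition}
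$$x+\sum_\sigma\sigma(h)^{-1}y_\sigma\,\sigma(h)+h^{-1}(\theta h)\,z\,(\theta h)^{-1}h=0.\eqno(3)$$
\vskip .2cm
\noindent After Furusho had removed the hexagons from the definition of a Drinfeld associator [7], Enriquez and Furusho took up the problem of removing the octagon from the cyclotomic definition, and solved it for $N=2$ [5]. For all $N$, Furusho proved in [8] that (1) implies the double shuffle relations for $h$. We solve the problem for all $N$, starting from these relations alone and with no hypothesis on the terms of low degree.
\vskip .3cm
\noindent {\bf Theorem 1.} {\it Let $N\ge 1$, let $h\in A$ be normalized, and let $\mu\in\overline k$ be a square root of $24(h|xy)$.
\vskip .1cm
\noindent (i) If $h$ satisfies the double shuffle relations, then it satisfies the octagon equation (2) for some generator $\zeta$ of $\Gamma$. If $\mu=0$, then it satisfies (2) for every $\zeta$, and also (3).
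\vskip .1cm
\noindent (ii) If $(g,h)$ satisfies the mixed pentagon equation (1), then the same conclusions hold, and $(g,h)$ is a cyclotomic associator with parameters $(\zeta,\mu)$.}
\vskip .3cm
\noindent {\bf Remark.} Our guiding idea comes from Schneps [12]. For $N=1$, she shows that a double shuffle derivation commutes with an involution exchanging two punctures, so that its behaviour at one of them is carried over to the other. Her involution is $-1$ on a torus, and the commutation comes from the parity of bialternal moulds. Here the involution is $\theta$, and the commutation is Theorem 2 below. At level $N$ it carries over the action of $\Gamma$ as well as the residue $x$, and this is what produces the octagon.

We obtain the parity by writing $\theta$ as a product of two antipodes. This device goes back to \'Ecalle [3], and a double antipode argument for $N=1$ was given by Ren [11]. Other proofs of the special action condition for $N=1$ are due to Enriquez and Furusho and to Kawamura (see [6]). The crossed product formalism is that of Yaddaden [13], and the passage from Lie algebras to torsors follows Drinfeld [2] and Racinet [10].
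\vskip .3cm
\noindent Lemmas 3 and 4 below lead to Theorem 2, and Lemmas 5-7 lead from there to Theorem 1. All our identities can be checked after extending scalars, so from now on $k$ is algebraically closed and contains ${\Bbb C}$.
\vskip .3cm
\noindent Let $V=\bigoplus_\sigma A\sigma$ be the crossed product, in which $\sigma a\sigma^{-1}=\sigma(a)$ for $a\in A$, and let $O=k[x]\otimes k[\Gamma]\subset V$. Since $y_\sigma=\sigma y\sigma^{-1}$, the algebra $V$ is the completed free product of $O$ and $k[y]$. It is spanned by the elements $f_0yf_1y\cdots yf_r$ with $f_i\in O$. The subalgebra $k\oplus Vy$ is free on the elements $x^{n-1}\sigma y$, and we identify it with $W$ by
$$Y_{n,\sigma}=-x^{n-1}\sigma y.$$
For a character $\chi$ of $\Gamma$ and a scalar or variable $v$, let $\epsilon_{\chi,v}$ be the character of $O$ given by $x\mapsto v$, $\sigma\mapsto\chi(\sigma)$. On polynomial elements of $V$ we define
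$$\eqalign{\pi_{\chi,v}(f_0yf_1\cdots yf_r)&=\epsilon_{\chi,v}(f_r)\,f_0y\cdots f_{r-1}y,\cr
\pi'_{\chi,v}(f_0yf_1\cdots yf_r)&=\epsilon_{\chi,v}(f_0)\,f_1y\cdots f_ry.}$$
The map $\pi_{1,0}$ extends $\pi$ to $V$, and we again call it $\pi$. We extend $\theta$ to an automorphism of $V$ by $\theta(\sigma)=\sigma^{-1}$.
\vskip .3cm
\noindent {\bf Definition of $\ds_N$.} Let $\psi\in A$ be a homogeneous Lie polynomial of degree $n\ge 1$ with $(\psi|x)=(\psi|y)=0$. Set
$$c_\sigma=(\psi|x^{n-1}y_\sigma),\qquad \tilde\psi=\psi+{{c_1}\over{n}}y^n,\qquad \psi_*=\pi(\tilde\psi).$$
The space $\ds_N$ is spanned by those $\psi$ for which $\psi_*$ is primitive for $\Delta_*$ and
$$c_\sigma+(-1)^nc_{\sigma^{-1}}=0\qquad(\sigma\in\Gamma).\eqno(4)$$
This is Racinet's Lie algebra ${\frak{dmr}}_0$. By Lemma 6, condition (4) matters only when $n\le 2$. We associate to $\psi$ the derivation $D=D_\psi$ of $V$ given by
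$$D(y)=0,\qquad D(f)=[\psi,f]\quad(f\in O).$$
It satisfies $D(y_\sigma)=[\psi-\sigma(\psi),y_\sigma]$, so it preserves $A$ and the Lie series in $A$. It also preserves $W$.
\vskip .3cm
\noindent {\bf Theorem 2.} {\it For every $\psi\in\ds_N$, the derivation $D_\psi$ of $V$ commutes with $\theta$.}
\vskip .3cm
\noindent To prove this we use generating series. Put $e_\chi={1\over N}\sum_\sigma\chi(\sigma)^{-1}\sigma$ and $R_\chi(v)=Ne_\chi(v-x)^{-1}$, expanded in powers of $v^{-1}$. Define
$$Y_\chi(v)=1-R_\chi(v)y=1+\sum_{n\ge 1}Y_{n,\chi}v^{-n},\qquad Y_{n,\chi}=\sum_\sigma\chi(\sigma)^{-1}Y_{n,\sigma}.$$
The $Y_{n,\chi}$ form a basis of the span of the letters of $W$, and the definition of $\Delta_*$ says exactly that each $Y_\chi(v)$ is group-like.

Let $S$ be the anti-involution of $V$ given by $x\mapsto-x$, $y\mapsto-y$, $\sigma\mapsto\sigma^{-1}$. It restricts to the antipode of $A$. Let $S'=\theta S$, which is the anti-automorphism $x\mapsto-z$, $y\mapsto-y$, $\sigma\mapsto\sigma$. Both send $y$ to $-y$, so the formulas
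$$S_W(ay)=-S(a)y,\qquad S'_W(ay)=-S'(a)y\qquad(a\in V)$$
define anti-automorphisms of $W$. Finally, for $\lambda\in k$, let $T_{\chi,\lambda}$ be the automorphism of the polynomial part of $V$ given by $x\mapsto x-\lambda$, $y\mapsto y$, $\sigma\mapsto\chi(\sigma)^{-1}\sigma$.
\vskip .3cm
\noindent {\bf Lemma 3.} {\it The maps $T_{\chi,\lambda}$ and $S_W$ are coalgebra automorphisms of the polynomial part of $W$, and $S'_W$ is the antipode of $W$.}
\vskip .2cm
\noindent Proof. The first two maps send $Y_{\chi'}(v)$ to $Y_{\chi\chi'}(v+\lambda)$ and $Y_{\chi'^{-1}}(-v)$ respectively, and these series are group-like. For the third, note that $e_\chi$ commutes with $x$ and $\bar y$, and that $Ne_\chi ye_\chi=e_\chi\bar y$. Hence for $m\ge 1$,
$$\bigl(R_\chi(v)y\bigr)^m=Ne_\chi\bigl((v-x)^{-1}\bar y\bigr)^{m-1}(v-x)^{-1}y.\eqno(5)$$
Summing over $m$ gives
$$Y_\chi(v)^{-1}=1+Ne_\chi(v-x-\bar y)^{-1}y=1+Ne_\chi(v+z)^{-1}y=S'_W\bigl(Y_\chi(v)\bigr).$$
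So $S'_W$ agrees with the antipode on generators.\qed
\vskip .3cm
\noindent Let $\tilde D=D+{{c_1}\over{n}}ad(y^n)$, so that $\tilde D(y)=0$ and $\tilde D(f)=[\tilde\psi,f]$ for $f\in O$. The last assertion of the next lemma is a form of a theorem of Racinet ([10], see also [13]). We give a full proof.
\vskip .3cm
\noindent {\bf Lemma 4.} {\it Let $\psi\in\ds_N$ be homogeneous. The polynomials $\xi=\pi_{\chi,v}(\tilde\psi)$ and $\eta=\pi'_{\chi,v}(\tilde\psi)$ in $W[v]$ have primitive coefficients, and $Y=Y_\chi(v)$ satisfies
$$\tilde D(Y)=\xi Y-Y\eta.\eqno(6)$$
In particular, $\tilde D$ is a coderivation of $(W,\Delta_*)$.}
\vskip .2cm
\noindent Proof. The map $T_{\chi,\lambda}$ fixes each $y_\sigma$ and each Lie polynomial without a term in $x$ alone, so it fixes $\tilde\psi$. Also $\pi_{\chi,\lambda}T_{\chi,\lambda}=T_{\chi,\lambda}\pi$. Thus $\pi_{\chi,\lambda}(\tilde\psi)=T_{\chi,\lambda}(\psi_*)$ is primitive for every $\lambda$, which proves the claim for $\xi$. By (4) we have $c_1=0$ when $n$ is even, so
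$$S(\tilde\psi)=-\tilde\psi.\eqno(7)$$
Since $S_W\pi'_{\chi,\lambda}=\pi_{\chi^{-1},-\lambda}S$, the claim for $\eta$ follows from Lemma 3.

Write $[\ \cdot\ ]_-$ for the part of a series involving negative powers of $v$, and let $R=R_\chi(v)$. For $f\in O$, the series $(f-\epsilon_{\chi,v}(f))R$ is a polynomial in $v$, so $fR=Rf=[\epsilon_{\chi,v}(f)R]_-$. Applying this to the last and first factors of the monomials of $\tilde\psi$ gives $\tilde\psi Ry=[\xi Ry]_-$ and $R\tilde\psi y=[Ry\,\eta]_-$. Therefore $\tilde D(Y)=[\xi Y-Y\eta]_-$, that is,
$$Q:=\xi Y-Y\eta=\tilde D(Y)+\sum_{j\ge 0}P_{j,\chi}v^j$$
for finitely many $P_{j,\chi}\in W$. We must show that these vanish.

As $\xi$ and $\eta$ are primitive and $Y$ is group-like, we have
$$\Delta_*(Q)=Q\otimes Y+Y\otimes Q.\eqno(8)$$
Take the coefficient of $v^{-1}$ in (8) and sum over $\chi$. The terms involving $\tilde D$ disappear, because $\sum_\chi Y_{1,\chi}=-Ny$ is killed by $\tilde D$. What remains is
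$$\sum_{j,\chi}\bigl(P_{j,\chi}\otimes Y_{j+1,\chi}+Y_{j+1,\chi}\otimes P_{j,\chi}\bigr)=0.$$
Grade the vector space $W$ by word length in the letters $Y_{n,\sigma}$. The component of length $(r,1)$ of this identity shows that $P_{j,\chi}$ has no terms of length $r\ne 1$. The length one part of $\sum_jP_{j,\chi}v^j$ is that of $\xi-\eta$. It comes from the part $\sum_\sigma c_\sigma\,ad(x)^{n-1}(y_\sigma)$ of $\tilde\psi$, and equals
$$\sum_\sigma\bigl(c_\sigma+(-1)^nc_{\sigma^{-1}}\bigr)\chi(\sigma)^{-1}(x-v)^{n-1}\sigma y.$$
This vanishes by (4), which proves (6). Now (8) is the coderivation identity on the generators of $W$, and it extends to $W$ because $\tilde D$ is a derivation.\qed
\vskip .3cm
\noindent {\bf Proof of Theorem 2.} We may assume $\psi$ homogeneous. By Lemmas 3 and 4,
$$S'_W\tilde D(Y)=-Y^{-1}\xi+\eta Y^{-1}=\tilde D(Y^{-1})=\tilde DS'_W(Y).$$
So $\tilde D$ commutes with $S'_W$ on $W$. Evaluating on $ay$ and using $\tilde D(y)=0$, we find $S'(\tilde Da)y=\tilde D(S'a)y$ for all $a\in V$. Right multiplication by $y$ is injective, so $\tilde D$ commutes with $S'$ on $V$.

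By (7), $\tilde D$ commutes with $S$ on $O$. It clearly does so on $y$, and hence on $V$. Therefore $\tilde D$ commutes with $\theta=S'S$. Since $\theta(y)=y$, the same holds for $D$.\qed
\vskip .3cm
\noindent {\bf Corollary 1.} {\it Every $\psi\in\ds_N$ satisfies the infinitesimal forms of (2) and (3): the element $\psi-\theta\psi$ is $\Gamma$-invariant, and
$$\sum_\sigma[\sigma(\psi),y_\sigma]+[\psi-\theta\psi,z]=0.$$}\par
\noindent Proof. Applying $\theta$ to $D(\sigma^{-1})=[\psi,\sigma^{-1}]$ gives $D(\sigma)=[\theta\psi,\sigma]$, so $\psi-\theta\psi$ commutes with $\sigma$. Applying $\theta$ to $D(x)=[\psi,x]$ gives $D(z)=[\theta\psi,z]$. The displayed identity is then the expansion of $D(x+\bar y+z)=0$.\qed
\vskip .3cm
\noindent Write $a=a_xx+\sum_\sigma a_{y_\sigma}y_\sigma$ for $a\in A$ without constant term, and let $tr$ be the projection to cyclic words. The Lie algebra $\krv_{N+1}$ (cf.~[1]) is spanned by the derivations $x\mapsto[x,a]$, $y_\sigma\mapsto[y_\sigma,b^\sigma]$, with $a$ and $b^\sigma$ Lie polynomials of a common degree $n$, which kill $z$ and whose divergence $tr(a_xx+\sum_\sigma b^\sigma_{y_\sigma}y_\sigma)$ is a multiple of $tr((-z)^n-x^n-\sum_\sigma y_\sigma^n)$. For $N=1$, the next statement is the main theorem of [12]. Cyclotomic Kashiwara-Vergne conditions were studied in [9], in connection with \'Ecalle's senary relation.
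\vskip .3cm
\noindent {\bf Corollary 2.} {\it The map $\psi\mapsto U_\psi=D_\psi-ad(\theta\psi)$ is an injective Lie morphism from $\ds_N$ to $\krv_{N+1}$.}
\vskip .2cm
\noindent Proof. The derivation $U_\psi$ kills $z$, and has $a=\theta\psi-\psi$ and $b^\sigma=\sigma(\psi)+a$. We have $tr(a)=0$, since $a$ is a sum of brackets if $n\ge 2$, and $a=0$ if $n=1$. The formula $Tr(w\sigma)=\delta_{\sigma,1}\sum_\tau tr(\tau(w))$, for $w\in A$, defines a trace on $V$. The divergence of $U_\psi$ is then $\sum_\tau tr(\tau(\psi_yy))=Tr(\pi\psi)$.

Write $-\log Y_\chi(v)=\sum_mL_{m,\chi}v^{-m}$. The $L_{m,\chi}$ are primitive and equal $Ne_\chi x^{m-1}y$ up to longer words, so they freely generate the Lie algebra of primitive elements of $W$. Thus $\psi_*\equiv\sum_\chi\lambda_\chi L_{n,\chi}$ modulo commutators, where $N\sum_\chi\lambda_\chi e_\chi=\sum_\sigma c_\sigma\sigma$. By (5),
$$Tr\bigl(\log Y_\chi(v)\bigr)=Tr\bigl(e_\chi\log(1-(v-x)^{-1}\bar y)\bigr)=Tr\bigl(e_\chi\log(1+z/v)-e_\chi\log(1-x/v)\bigr).$$
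Hence $Tr(L_{n,\chi})={1\over n}tr((-z)^n-x^n)$. Since $\sum_\chi\lambda_\chi=c_1$, we obtain
$$Tr(\pi\psi)={{c_1}\over{n}}\,tr\Bigl((-z)^n-x^n-\sum_\sigma y_\sigma^n\Bigr).$$

The bracket of $\ds_N$ is defined so that $\psi\mapsto D_\psi-ad(\psi)$ is a Lie morphism [10]. So $U$ respects brackets up to an inner derivation of degree $\ge 2$ killing $z$, and such a derivation is zero. Finally, $U_\psi(y)=[y,\theta\psi]$ vanishes only if $\psi\in ky$, that is, if $\psi=0$.\qed
\vskip .3cm
\noindent We now pass from Lie polynomials to group-like series.
\vskip .3cm
\noindent {\bf Lemma 5.} {\it Let $\psi\in\ds_N$ be homogeneous of degree $n$, and define $s(w)=D(w)+w\psi$ for $w\in V$. If $h$ is normalized, then so is $h'=\exp(s)(h)$. It agrees with $h+\psi$ in degrees $\le n$, and on all words containing at most one letter $y_\sigma$. If $h$ satisfies the double shuffle relations, or (2), or (3), then so does $h'$.}
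\vskip .2cm
\noindent Proof. On $A$, the operator $s$ is a coderivation, so $h'$ is group-like. It raises the degree by $n$ and the number of letters $y_\sigma$ by at least one. Every word of $h-1$ contains such a letter, so the first assertions follow.

We have $s(wf)=s(w)f$ for $f\in O$. Hence $\pi s=s_W\pi$, where $s_W(w)=D(w)+w\pi(\psi)$ for $w\in W$. The operator $s_W$ commutes with left multiplication by $y$. The exponential factor in $h'_*$ is $e^{c_1y^n/n}$ times the one in $h_*$. Therefore $h'_*=\exp(s_*)(h_*)$, where
$$s_*(w)=s_W(w)+{{c_1}\over{n}}y^nw=\tilde D(w)+w\psi_*.$$
By Lemma 4, $s_*$ is a coderivation of $W$. So $h'_*$ is group-like if $h_*$ is.

Let $E=\exp(D)$ and $p=\exp(s)(1)$, so that $\exp(s)(w)=E(w)p$. From $s(wf)=s(w)f$ we get $E(f)p=pf$, and hence
$$h'fh'^{-1}=E(hfh^{-1})\eqno(9)$$
for all $f$ in the completion of $O$. Inside $V$, equation (2) is equivalent to
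$$e^{\mu y/2}\,\theta(M)\,e^{\mu y/2}\,M=1,\qquad M=h\,\zeta e^{\mu x/N}h^{-1},$$
and (3) is equivalent to
$$hxh^{-1}+\sum_\sigma(h\sigma h^{-1})\,y\,(h\sigma h^{-1})^{-1}+\theta(hxh^{-1})=0.$$
The automorphism $E$ fixes $y$, and commutes with $\theta$ by Theorem 2. By (9), it turns each of these equations for $h$ into the same equation for $h'$.\qed
\vskip .3cm
\noindent The next two lemmas use the map $(\alpha,\beta)\mapsto(\alpha\beta,\alpha^{-1})$ on $\Gamma^2$. With $\gamma=(\alpha\beta)^{-1}$, it runs through the cycle
$$(\alpha,\beta),\ \ (\gamma^{-1},\alpha^{-1}),\ \ (\beta,\gamma),\ \ (\alpha^{-1},\beta^{-1}),\ \ (\gamma,\alpha),\ \ (\beta^{-1},\gamma^{-1}).\eqno(10)$$
The first of them is also found in [10].
\vskip .3cm
\noindent {\bf Lemma 6.} {\it If $\psi$ is a homogeneous Lie polynomial of degree $n\ge 3$ and $\psi_*$ is primitive, then (4) holds.}
\vskip .2cm
\noindent Proof. Put $C(\alpha,\beta;u,v)=\sum(\psi|x^iy_\alpha x^jy_{\alpha\beta})u^iv^j$ and $K(u,v)=\sum u^iv^j$, with both sums over $i+j=n-2$. The primitivity of $\psi_*$ and of $\psi$ give, respectively,
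$$C(\alpha,\beta;u,v)+C(\beta,\alpha;v,u)=c_{\alpha\beta}K(u,v),$$
$$C(\beta,\alpha;v,u)+C(\alpha\beta,\alpha^{-1};v,v-u)=0.$$
Subtract, and sum along (10), with $(u,v)$ running through $(1,0)$, $(0,-1)$, $(-1,-1)$, $(-1,0)$, $(0,1)$, $(1,1)$. The terms in $C$ cancel. Writing $d(\sigma)=c_\sigma+(-1)^nc_{\sigma^{-1}}$, we are left with
$$d(\gamma^{-1})+d(\beta^{-1})+(n-1)d(\alpha)=0.$$
For $\beta=1$ this reads $n\,d(\alpha)+d(1)=0$. So $d(1)=0$, and then $d=0$.\qed
\vskip .3cm
\noindent {\bf Lemma 7.} {\it Let $h$ satisfy the double shuffle relations, and let $\mu^2=24(h|xy)$. Put
$$\varphi(\sigma)=(h|y_\sigma)-(h|y_{\sigma^{-1}}),\qquad q(\sigma)=(h|xy_\sigma)+(h|xy_{\sigma^{-1}}).$$
Then $q$ is determined by $\varphi$ and $\mu$, and there is a generator $\zeta$ of $\Gamma$ such that
$$\varphi(\zeta^j)=\mu\Bigl({j\over N}-{1\over 2}\Bigr)\qquad(0<j<N).\eqno(11)$$}\par
\noindent Proof. Put $c(\sigma)=(h|y_\sigma)$ and $C(\alpha,\beta)=(h|y_\alpha y_{\alpha\beta})$. For $(\alpha,\beta)\ne(1,1)$, the fact that $h_*$ and $h$ are group-like gives
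$$C(\alpha,\beta)+C(\beta,\alpha)=c(\alpha)c(\beta)+(h|xy_{\alpha\beta}),$$
$$C(\beta,\alpha)+C(\alpha\beta,\alpha^{-1})=c(\beta)c(\alpha\beta).$$
Subtracting and summing along (10), we obtain
$$\varphi(\alpha)\varphi(\beta)+\varphi(\beta)\varphi(\gamma)+\varphi(\gamma)\varphi(\alpha)+q(\alpha)+q(\beta)+q(\gamma)=0.\eqno(12)$$
We have $q(1)=\mu^2/12$. Taking $\gamma=1$ in (12) gives $2q(\alpha)=\varphi(\alpha)^2-q(1)$ for $\alpha\ne 1$, which proves the first claim. When $\alpha,\beta,\gamma$ all differ from $1$, substituting these values into (12) yields
$$\bigl(\varphi(\alpha)+\varphi(\beta)+\varphi(\gamma)\bigr)^2=\mu^2/4.\eqno(13)$$

If $\mu=0$, then $\varphi$ is a homomorphism from $\Gamma$ to $k$. So $\varphi=0$, and (11) holds for every $\zeta$.

If $\mu\ne 0$, set $F(1)=0$ and $F(\sigma)=\varphi(\sigma)/\mu+1/2$ for $\sigma\ne 1$. Then $F(\sigma)+F(\sigma^{-1})=1$ for $\sigma\ne 1$. Together with (13), this shows that
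$$F(\alpha)+F(\beta)-F(\alpha\beta)\in\{0,1\}\qquad(\alpha,\beta\in\Gamma).$$
Summing over $\beta=\alpha,\alpha^2,\ldots,\alpha^{N-1}$ gives $NF(\alpha)\in\{0,\ldots,N-1\}$. So $NF$ induces a homomorphism $\Gamma\rightarrow{\Bbb Z}/N{\Bbb Z}$. It is injective, because $F(\sigma)=1-F(\sigma^{-1})\ne 0$ for $\sigma\ne 1$. The preimage $\zeta$ of $1$ satisfies (11).\qed
\vskip .3cm
\noindent {\bf Proof of Theorem 1.} (i) Choose $\zeta$ as in Lemma 7, and identify $\Gamma$ with the complex $N$-th roots of unity by $\zeta\mapsto e^{2\pi i/N}$. Let $\Phi=G_1^{-1}G_0$ be the cyclotomic KZ associator, where $G_0\sim t^x$ at $0$ and $G_1\sim(1-t)^y$ at $1$ are solutions on $(0,1)$ of
$$G'(t)=\Bigl({x\over t}+\sum_\sigma{{y_\sigma}\over{t-\sigma}}\Bigr)G(t).$$
The series $\Phi$ is normalized and satisfies the double shuffle relations [10]. It satisfies (2) with parameters $(\zeta,-2\pi i)$, which expresses the triviality of the holonomy around the sector $0<\arg t<2\pi/N$ [4]. Moreover $(\Phi|xy)=(2\pi i)^2/24$, and $(\Phi|y_\sigma)=\log(1-\sigma^{-1})$ for $\sigma\ne 1$.

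Let $h_1$ be obtained from $\Phi$ by multiplying every variable by $-\mu/2\pi i$. Then $h_1$ satisfies the double shuffle relations, the octagon with parameters $(\zeta,\mu)$, and (11), and $(h_1|xy)=\mu^2/24$.

We construct inductively normalized series $h_n$ which satisfy the double shuffle relations and this octagon, have $(h_n|xy)=\mu^2/24$, and agree with $h$ in degrees $<n$. Given $h_n$, let $\psi$ be the degree $n$ part of $h-h_n$. Both series are normalized, so $\psi$ is a Lie polynomial with $(\psi|x)=(\psi|y)=0$. The group-like series $h_*$ and $(h_n)_*$ agree in degrees $<n$ and differ by $\psi_*$ in degree $n$, so $\psi_*$ is primitive.

Next we check (4). For $n=1$ it holds because $h$ and $h_1$ both satisfy (11). For $n=2$ it holds because $h$ and $h_2$ have the same $\varphi$ and $\mu$, and hence the same $q$ by Lemma 7. For $n\ge 3$ it is Lemma 6. Thus $\psi\in\ds_N$. Since $(\psi|xy)=0$, Lemma 5 shows that $h_{n+1}=\exp(s)(h_n)$ has all the required properties.

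The $h_n$ converge to $h$, so $h$ satisfies (2). If $\mu=0$, then $h_1=1$ satisfies (3), and (2) for every $\zeta$. By Lemma 5 these equations pass to all the $h_n$, and so to $h$.
\vskip .2cm
\noindent (ii) By Furusho's theorem [8], a normalized $h$ which satisfies (1) with some group-like $g$ satisfies the double shuffle relations. So (i) applies.

It remains to see that $g$ is an associator with parameter $\mu$ (compare [5]). Let $\bar h(x,y)$ be obtained from $h$ by setting $y_\sigma=0$ for $\sigma\ne 1$, and set $t^{ij}_\sigma=0$ for $\sigma\ne 1$ in (1). The series $\bar h$ is group-like without linear terms, so it equals $1$ on commuting arguments. Setting also $t^{1i}=0$ therefore gives $g=\bar h$. Hence $g$ satisfies Drinfeld's pentagon equation, and $24(g|xy)=\mu^2$. By [7], these two conditions imply the two hexagon equations with parameter $\mu$.\qed
\vskip .3cm
\noindent {\bf Remark.} We needed $k$ to be a field only to deduce (11) from (13). Over any commutative ${\Bbb Q}$-algebra, the same induction, carried out after tensoring with ${\Bbb C}$, derives (2) from the double shuffle relations, (11) and $(h|xy)=\mu^2/24$. So the octagon relations among multiple polylogarithms at $N$-th roots of unity lie in the ideal generated by these relations.

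\vskip 1cm
\noindent {\bf References.}
\vskip .4cm
\noindent [1] A.~Alekseev, C.~Torossian, The Kashiwara-Vergne conjecture and Drinfeld's associators, {\it Annals of Math.} {\bf 175} (2012), 415-463.
\vskip .2cm
\noindent [2] V.~Drinfeld, On quasitriangular quasi-Hopf algebras and a group closely connected with ${\rm Gal}(\overline{\Bbb Q}/{\Bbb Q})$, {\it Leningrad Math. J.} {\bf 2} (1991), 829-860.
\vskip .2cm
\noindent [3] J.~\'Ecalle, The flexion structure and dimorphy: flexion units, singulators, generators, and the enumeration of multizeta irreducibles, in {\it Asymptotics in Dynamics, Geometry and PDEs; Generalized Borel Summation II}, Edizioni della Normale, Pisa, 2011, 27-211.
\vskip .2cm
\noindent [4] B.~Enriquez, Quasi-reflection algebras and cyclotomic associators, {\it Selecta Math.} {\bf 13} (2007), 391-463.
\vskip .2cm
\noindent [5] B.~Enriquez, H.~Furusho, Mixed pentagon, octagon, and Broadhurst duality equations, {\it J. Pure Appl. Algebra} {\bf 216} (2012), 982-995.
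\vskip .2cm
\noindent [6] B.~Enriquez, H.~Furusho, Double shuffle Lie algebra and special derivations, arXiv:2505.02265.
\vskip .2cm
\noindent [7] H.~Furusho, Pentagon and hexagon equations, {\it Annals of Math.} {\bf 171} (2010), 545-556.
\vskip .2cm
\noindent [8] H.~Furusho, Geometric interpretation of double shuffle relation for multiple $L$-values, in {\it Galois-Teichm\"uller Theory and Arithmetic Geometry}, Adv. Stud. Pure Math. 63, Mathematical Society of Japan, 2012.
\vskip .2cm
\noindent [9] H.~Furusho, N.~Komiyama, Kashiwara-Vergne and dihedral bigraded Lie algebras in mould theory, {\it Ann. Fac. Sci. Toulouse Math.} {\bf 32} (2023).
\vskip .2cm
\noindent [10] G.~Racinet, Doubles m\'elanges des polylogarithmes multiples aux racines de l'unit\'e, {\it Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 95} (2002), 185-231.
\vskip .2cm
\noindent [11] M.~Ren, Double shuffle relations and double antipodes, arXiv:2607.28163.
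\vskip .2cm
\noindent [12] L.~Schneps, The double shuffle Lie algebra injects into the Kashiwara-Vergne Lie algebra, arXiv preprint, April 2025.
\vskip .2cm
\noindent [13] K.~Yaddaden, Crossed product interpretation of the double shuffle Lie algebra attached to a finite abelian group, arXiv preprint.

\bye
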